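# An identity in distribution between periodic and full-space polymers, and the Lyapunov spectrum of the stochastic heat equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We identify the stationary state of $k$ non-intersecting O'Connell–Yor polymers on a cylinder with a family of partition functions of a tilted log-gamma polymer in a rectangle. From this identity we obtain all Lyapunov exponents of the stochastic heat equation with multiplicative space-time white noise on a circle of length $L$:
$$\gamma_j=-\frac1{24}-\frac{2j-1}{2L}-\frac{2\pi^2\lfloor j/2\rfloor^2}{L^2},\qquad j\geq1 .$$
We also prove the formula for the free energy of a positive density of non-intersecting lines in a random medium, which Kardar and Emig derived by the replica method.

## 1. Introduction and main results

### 1.1. Preface

The stochastic heat equation $\partial_t\mathcal Z=\frac12\partial_x^2\mathcal Z+\xi\mathcal Z$ on a circle of length $L$ describes a directed polymer on a cylinder, and $\log\mathcal Z$ solves the periodic Kardar–Parisi–Zhang (KPZ) equation. The propagator is a product of independent random compact operators, so it has Lyapunov exponents $\gamma_1\geq\gamma_2\geq\cdots$. The first one is the free energy of the polymer. Its value $-\frac1{24}-\frac1{2L}$ is well known, and can be computed from the invariance of the Brownian bridge (see [BD00, GK24]).

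The other exponents have two interpretations. The gap $\gamma_1-\gamma_2$ governs the synchronization of KPZ solutions driven by the same noise, which is known to be exponentially fast [Ros22]. With a suitable boundary condition, $\gamma_1+\dots+\gamma_k$ is the free energy of $k$ non-intersecting polymers. This model of domain walls or flux lines in a disordered plane was studied by Kardar and Nelson [KN85]. Kardar [Kar87] and Emig and Kardar [EK01] analyzed it with the non-rigorous replica Bethe ansatz. At line density $\rho$, the predicted free energy per unit area is
$$-\frac{\rho}{24}-\frac{\rho^2}{2}-\frac{\pi^2\rho^3}{6}.\tag{1.1}$$
Two non-crossing polymers on a cylinder are the subject of the recent physics paper [DLLD26], and many non-intersecting polymers in planar domains are considered in [JO20]. To our knowledge, neither (1.1) nor the value of any $\gamma_j$ with $j\geq2$ has been established rigorously.

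The missing ingredient is an invariant measure for a $k$-dimensional space of solutions. On the line, one was found in [BLD23]. On the circle, [CGS24] constructs jointly invariant measures for positive solutions with prescribed slopes. Here we need $k$ linearly independent solutions with the same boundary condition, and their span contains functions that change sign.

Our identity resembles that of Barraquand and Wang [BW23]. They solved a half-space polymer by matching it in distribution with a full-space log-gamma polymer in a rectangle, whose Laplace transform is known from the geometric RSK correspondence and the Plancherel theory of Whittaker functions. We find such a match for the cylinder, with one row of the rectangle for each path and one column for each vacant site. The point-to-point Laplace transform then appears as the normalizing constant of the invariant measure, and the free energy is its logarithmic derivative. To reach the stochastic heat equation, we prove a bound on the finite-time free energy that is uniform in the lattice spacing, and we continue analytically in the boundary condition.

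### 1.2. The two polymer models

Fix integers $1\leq k<n$ and a real number $r>0$, and set $m=n-k$. Let $\mathcal X$ be the set of $k$-element subsets of $\mathbb Z/n\mathbb Z=\{1,\dots,n\}$, and let $J_0=\{1,\dots,k\}$. The first model is a periodic, multi-path version of the polymer of [OY01].

**Definition 1.1** (Non-intersecting polymers on a cylinder). Let $B_1,\dots,B_n$ be independent standard Brownian motions. A *trajectory* is a path $X:[0,t]\to\mathcal X$ with finitely many jumps, each of which moves one element $i$ to the vacant site $i+1$. Set
$$\mathbf G_t(J,I)=\int_{X:I\to J}r^{\#\text{jumps}}\exp\Big(\sum_{i=1}^n\int_0^t\mathbf 1_{i\in X_u}\,dB_i(u)\Big)\,dX,$$
where $dX$ sums over jump sequences and integrates over ordered jump times.

For $t>0$ the matrix $\mathbf G_t$ has positive entries. By Kingman's theorem, $t^{-1}\log\|\mathbf G_t\|$ converges in $L^1$ to a constant $f_k(n,r)$, the *free energy*.

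**Definition 1.2** (Tilted log-gamma polymer). Let $w=(w_{a,b})_{1\leq a\leq k,\,1\leq b\leq m}$ be a positive array. The weight of a family of up-right paths is the product of the entries that it visits. Let $Z(k,m)$ be the total weight of the paths from $(1,1)$ to $(k,m)$. For $J\in\mathcal X$, let $Z^\square(J)$ be the total weight of the families of vertex-disjoint paths
$$\text{from }\{(a,1):a\in J_0\setminus J\}\quad\text{to}\quad\{(k,b):k+b\in J\setminus J_0\},$$
so that $Z^\square(J_0)=1$. We give $w$ the law
$$\frac1{\mathcal N(r)}\exp\Big(-r\sum_{a,b}\frac1{w_{a,b}}-rZ(k,m)\Big)\prod_{a,b}\frac{dw_{a,b}}{w_{a,b}}.\tag{1.2}$$

The normalizing constant $\mathcal N(r)$ is finite by Corollary 2.4. One obtains (1.2) by tilting independent inverse-gamma weights by $e^{-rZ(k,m)}$ and sending their shape parameter to $0$.

### 1.3. An identity in distribution

**Theorem 1.3.** *For every $I\in\mathcal X$, as $t\to\infty$,*
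$$\Big(\frac{\mathbf G_t(J,I)}{\mathbf G_t(J_0,I)}\Big)_{J\in\mathcal X}\ \overset{(d)}{\longrightarrow}\ \big(Z^\square(J)\big)_{J\in\mathcal X}.$$
*If the polymer starts from the vector $Z^\square$, independent of the $B_i$, then its ratios have the law of $Z^\square$ at every time.*

Write $\mathrm i=\sqrt{-1}$, and let $s_k(\boldsymbol\lambda)=\frac1{(2\pi\mathrm i)^kk!}\prod_{a\neq b}\Gamma(\lambda_a-\lambda_b)^{-1}$ be the Sklyanin density.

**Corollary 1.4.** *We have $f_k(n,r)=-\frac rn\,\partial_r\log\mathcal N(r)$. For $2k\leq n$ and any $\mu>0$, this reads*
$$f_k(n,r)=\frac{\int_{(\mu+\mathrm i\mathbb R)^k}\big(\sum_a\lambda_a\big)\prod_a\big(r^{-\lambda_a}\Gamma(\lambda_a)\big)^n\,s_k(\boldsymbol\lambda)\,d\boldsymbol\lambda}{\int_{(\mu+\mathrm i\mathbb R)^k}\prod_a\big(r^{-\lambda_a}\Gamma(\lambda_a)\big)^n\,s_k(\boldsymbol\lambda)\,d\boldsymbol\lambda}.\tag{1.3}$$
*The remaining cases follow from $f_k(n,r)=f_{n-k}(n,r)$.*

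### 1.4. Stochastic heat equation

**Definition 1.5.** Let $\mathbb T=\mathbb R/L\mathbb Z$ and let $\xi$ be a white noise on $\mathbb R\times\mathbb T$. For $\theta\in\mathbb C$, let $P^\theta_t=\exp(\frac t2(\partial_x+\theta)^2)$, acting on $L^2(\mathbb T)$. The propagator of the Itô equation $\partial_t\mathcal Z=\frac12(\partial_x+\theta)^2\mathcal Z+\xi\mathcal Z$ is the random Hilbert–Schmidt operator
$$A^\theta_t=\sum_{j\geq0}\int_{0<t_1<\dots<t_j<t}P^\theta_{t-t_j}\,\xi(dt_j)\,P^\theta_{t_j-t_{j-1}}\cdots\xi(dt_1)\,P^\theta_{t_1},\tag{1.4}$$
where $\xi$ acts by multiplication. Define
$$F_k(\theta)=\gamma_1(\theta)+\dots+\gamma_k(\theta)=\lim_{t\to\infty}t^{-1}\,\mathbb E\log\|{\wedge^k}A^\theta_t\|.$$

The periodic equation is the case $\theta=0$. A general $\theta$ corresponds to the boundary condition $\mathcal Z(x+L)=e^{\theta L}\mathcal Z(x)$. By Kingman's theorem, $\gamma_j(\theta)$ is the almost sure growth rate of the $j$-th singular value of $A_t^\theta$, along the multiples of any fixed time.

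**Theorem 1.6.** *Let $L>0$ and $\theta\in\mathbb C$. Let $\gamma^0_1(\theta)\geq\gamma^0_2(\theta)\geq\cdots$ be the exponents of the equation without noise, that is, the numbers $\frac12\Re\big[(\theta+2\pi\mathrm il/L)^2\big]$ for $l\in\mathbb Z$. Then for all $j\geq1$,*
$$\gamma_j(\theta)=\gamma_j^0(\theta)-\frac{2j-1}{2L}-\frac1{24}.$$

Taking $\theta=0$ gives the formula in the abstract. In particular the spectrum is simple, and
$$\gamma_1-\gamma_2=\frac1L+\frac{2\pi^2}{L^2}.$$

Set $\theta_k=\mathrm i\pi(k-1)/L$. Up to factors of modulus one, the kernel of $\wedge^kA_t^{\theta_k}$ is the scaling limit of $\mathbf G_t$ (see Section 5.1). It is the partition function of $k$ non-intersecting continuum polymers.

**Corollary 1.7.** *The free energy $F_k(\theta_k)$ of $k$ non-intersecting continuum polymers on $\mathbb T$ equals*
$$F_k^*:=-\frac k{24}-\frac{k^2}{2L}-\frac{\pi^2k(k^2-1)}{6L^2}.$$
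*Hence $F_k(\theta_k)/L$ converges to (1.1) when $L\to\infty$ and $k/L\to\rho$.*

### 1.5. Outline

Section 2 relates the log-gamma polymer to the positive Grassmannian. Theorem 1.3 and Corollary 1.4 are proved in Section 3. Section 4 treats the large $n$ limit of the free energy, and Section 5 contains the proof of Theorem 1.6.

## 2. The positive Grassmannian and the log-gamma polymer

### 2.1. A potential and a volume form

Let $\sigma=(-1)^{k-1}$. We extend the columns $v_1,\dots,v_n$ of a real $k\times n$ matrix $v$ by $v_{i+n}=\sigma v_i$. For $J\in\mathcal X$, let $\Delta_J$ be the corresponding maximal minor, with columns in increasing order. The positive Grassmannian $\mathrm{Gr}_+$ is the set of row spaces of matrices whose minors $\Delta_J$ are nonzero and of one sign.

On $\mathrm{Gr}_+$, set $\tau_i=\det(v_i,\dots,v_{i+k-1})$ and expand
$$v_{i-1}=\sum_{l=1}^kc_{i,l}\,v_{i+l-1}.\tag{2.1}$$
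The coefficients are $n$-periodic in $i$ and depend only on the row space. Define
$$c_i=c_{i,1}=\frac{\det(v_{i-1},v_{i+1},\dots,v_{i+k-1})}{\tau_i},\qquad\mathcal W=\sum_{i=1}^nc_i.$$
Each point of $\mathrm{Gr}_+$ has a unique representative $(v_1,\dots,v_k\,|\,z)$ with $v_i=(-1)^{k-i}e_i$ for $i\leq k$, where $z$ is a $k\times m$ matrix. In this chart, let
$$\Omega=\frac{dz}{\prod_{i=1}^n|\tau_i|}.$$
These objects come from mirror symmetry: $\mathcal W$ is the superpotential of Marsh and Rietsch [MR20], which extends that of [EHX97].

Let $V$ be the vector field of the flow $\dot v_i=v_{i-1}$. Let $D_j$ be the generator of the dilations of the column $v_j$, with $j$ taken modulo $n$. Note that $V\log|\tau_i|=c_i$.

**Proposition 2.1.** *With respect to $\Omega$, we have $\operatorname{div}D_j=0$ and $\operatorname{div}V=-\mathcal W$.*

*Proof.* Let $v$ be a normalized representative and let $g\in GL_n$. Write $vg=hv'$ with $h\in GL_k$ and $v'$ normalized. The standard Jacobian of the fractional linear map $z\mapsto z'$ is $|\det g|^k|\det h|^{-n}$. Since $\tau_i(vg)=\det h\cdot\tau_i(v')$,
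$$\frac{g^*\Omega}{\Omega}=|\det g|^k\prod_{i=1}^n\frac{|\tau_i(v)|}{|\tau_i(vg)|}.$$
For diagonal $g$ this equals $1$, because each column occurs in $k$ of the $\tau_i$. The flow of $V$ is generated by a matrix of trace zero, so along it the derivative of the ratio is $-\sum_ic_i$. ∎

### 2.2. Polymer coordinates

Given $w$, let $z_{a,b}$ be the total weight of the paths from $(a,1)$ to $(k,b)$, and let $v(w)$ be the normalized matrix built from $z$. This is a case of Postnikov's network parametrization [Pos06].

**Proposition 2.2.** *The map $w\mapsto v(w)$ is a diffeomorphism from $\mathbb R_{>0}^{km}$ onto $\mathrm{Gr}_+$. In these coordinates,*
$$\frac{\Delta_J}{\Delta_{J_0}}=Z^\square(J),\qquad\Omega=\prod_{a,b}\frac{dw_{a,b}}{w_{a,b}},\qquad\mathcal W=\sum_{a,b}\frac1{w_{a,b}}+Z(k,m).$$

*Proof.* *Step 1: the minors.* Let $p=|J\cap J_0|$ and $q=k-p$. Expanding $\Delta_J$ along its first $p$ columns gives a $q\times q$ minor of $z$, with the sign $(-1)^{kp+p(p+1)/2}$. Disjoint paths reverse the order of the indices, so the Lindström–Gessel–Viennot lemma evaluates this minor as $(-1)^{q(q-1)/2}Z^\square(J)$. The total sign is $(-1)^{k(k-1)/2}$, which does not depend on $J$.

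*Step 2: bijectivity.* For $q=\min(b,k-a+1)$, take the sources in rows $a,\dots,a+q-1$ and the sinks in columns $b-q+1,\dots,b$. There is only one disjoint family, and its weight is
$$R_{a,b}=\prod_{a'\geq a,\ b'\leq b}w_{a',b'}.$$
The map $w\mapsto R$ is a monomial bijection of $\mathbb R_{>0}^{km}$. In the corresponding minor of $z$, the entry $z_{a,b}$ has coefficient $\pm R_{a+1,b-1}$, where an empty product is $1$. All its other entries have indices $a'\geq a$, $b'\leq b$. These minors therefore determine a point of $\mathrm{Gr}_+$ entry by entry, which gives a smooth inverse.

*Step 3: the volume form.* The entry $z_{a,b}$ depends only on the $w_{a',b'}$ with $a'\geq a$ and $b'\leq b$. Exactly one of its paths visits $(a,b)$. The Jacobian matrix is thus triangular, with
$$w_{a,b}\frac{\partial z_{a,b}}{\partial w_{a,b}}=\prod_{b'\leq b}w_{a,b'}\prod_{a'>a}w_{a',b}.$$
The product of these entries is $\prod_{a,b}w_{a,b}^{m-b+a}$. This equals $\prod_i|\tau_i|$, because $|\tau_1|=1$, $|\tau_{b+1}|=R_{1,b}$ for $1\leq b\leq m$, and $|\tau_{m+a}|=R_{a,m}$ for $2\leq a\leq k$.

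*Step 4: the potential.* Put $x_{a,b}=1/w_{a,b}$ for $b\geq1$ and $x_{a,b}=0$ for $b\leq0$. Define vectors $u(a,b)\in\mathbb R^k$ as follows. Set $u(0,b)=0$, and $u(a,-l)=(-1)^le_{a-l}$ for $l\geq0$, where $e_j=0$ if $j\leq0$. Inside the rectangle, set $u(a,b)=w_{a,b}\big(u(a-1,b)+u(a,b-1)\big)$. Then $u(k,b)=v_{k+b}$ for $1-k\leq b\leq m$, and
$$u(a-1,b)=x_{a,b}\,u(a,b)-u(a,b-1)\qquad(1\leq a\leq k,\ b\leq m).$$
Iterating this relation up to row $k$ gives, for $0\leq a<k$ and $1\leq b\leq m$,
$$(-1)^{k-a}u(a,b)\equiv v_{a+b}-\Big(\sum_{a'=a+1}^kx_{a',\,a+b+1-a'}\Big)v_{a+b+1}\pmod{v_{a+b+2},\dots,v_{k+b}}.$$
The left side vanishes when $a=0$. When $b=m$, it lies in the span of $e_1,\dots,e_a$, which is the span of $v_{n+1},\dots,v_{n+a}$. Comparing these two cases with (2.1), we get
$$c_d=\sum_{a+b=d}\frac1{w_{a,b}},\qquad2\leq d\leq n.$$
Finally, $c_1$ is the coefficient of $v_1=\sigma e_1$ in $v_0=\sigma v_n$, which is $z_{1,m}=Z(k,m)$. ∎

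### 2.3. The normalizing constant

The next formula is proved with the geometric RSK correspondence and the Whittaker–Plancherel theorem.

**Proposition 2.3** ([COSZ14, Theorem 3.9], in the form of [BW23, Proposition 4.1]). *Let $k\leq m$, and let the $1/w_{a,b}$ be independent $\operatorname{Gamma}(\delta)$ variables. For $q,\mu>0$,*
$$\mathbb E\big[e^{-qZ(k,m)}\big]=\Gamma(\delta)^{-km}\int_{(\mu+\mathrm i\mathbb R)^k}\prod_{a=1}^kq^{-\lambda_a}\,\Gamma(\lambda_a)^k\,\Gamma(\lambda_a+\delta)^m\ s_k(\boldsymbol\lambda)\,d\boldsymbol\lambda.$$

**Corollary 2.4.** *The constant $\mathcal N(r)$ is finite and is unchanged when $k$ and $m$ are exchanged. For $k\leq m$, it equals the denominator in (1.3).*

*Proof.* The symmetry follows by transposing $w$, so assume $k\leq m$. Since $Z(k,m)$ is homogeneous of degree $n-1$, rescaling $w$ gives
$$\mathcal N(r)=\int\exp\Big(-\sum\frac1{w_{a,b}}-r^nZ(k,m)\Big)\prod\frac{dw_{a,b}}{w_{a,b}}.$$
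Multiply the formula of Proposition 2.3 by $\Gamma(\delta)^{km}$ and take $q=r^n$. The left side becomes the integral above with an extra factor $(\prod w_{a,b})^{-\delta}$. As $\delta\downarrow0$ it tends to $\mathcal N(r)$, by monotone convergence on $\{\prod w_{a,b}\geq1\}$ and dominated convergence on the complement. By Stirling's formula, the integrand on the right is bounded, uniformly in $\delta\leq1$, by a polynomial times $\exp\big(\pi(k-1-\frac n2)\sum_a|\Im\lambda_a|\big)$. We may therefore set $\delta=0$ there. ∎

## 3. Proof of Theorem 1.3

Consider the Stratonovich equation
$$dv_i=r\,v_{i-1}\,dt+v_i\circ dB_i,\qquad1\leq i\leq n,\qquad v_0=\sigma v_n.\tag{3.1}$$
By multilinearity, the minors satisfy
$$d\Delta_J=r\sum_{i\in J,\ i-1\notin J}\Delta_{(J\setminus\{i\})\cup\{i-1\}}\,dt+\Delta_J\circ\sum_{i\in J}dB_i.$$
For $i=1$, the sign $\sigma$ cancels the sign of the cyclic reordering of the columns. Iterating the integral form of this equation gives $\Delta(t)=\mathbf G_t\Delta(0)$. In particular, the row space of $v(t)$ is a diffusion that never leaves $\mathrm{Gr}_+$. Its generator is $\mathcal L=rV+\frac12\sum_jD_j^2$.

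**Proposition 3.1.** *The probability measure $\nu=\mathcal N(r)^{-1}e^{-r\mathcal W}\Omega$ is invariant for this diffusion.*

*Proof.* By Proposition 2.1, the adjoint of $\mathcal L$ with respect to $\Omega$ satisfies
$$e^{r\mathcal W}\mathcal L^*e^{-r\mathcal W}=r\Big(\mathcal W-\frac12\sum_jD_j^2\mathcal W\Big)+r^2\Big(V\mathcal W+\frac12\sum_j(D_j\mathcal W)^2\Big).\tag{3.2}$$
The function $c_i$ has degree $1$ in $v_{i-1}$, degree $-1$ in $v_i$, and degree $0$ in the other columns. Hence $D_j\mathcal W=c_{j+1}-c_j$ and $D_j^2\mathcal W=c_{j+1}+c_j$. The first bracket in (3.2) vanishes.

For the second bracket, apply $V$ to (2.1) and subtract the relation (2.1) with index $i-1$. This gives
$$\sum_l(Vc_{i,l})\,v_{i+l-1}=\sum_l(c_{i-1,l}-c_{i,l})\,v_{i+l-2}.$$
Expand $v_{i-1}$ on the right by (2.1) and compare the coefficients of $v_i$. With the convention $c_{i,2}=0$ when $k=1$,
$$Vc_i=(c_{i-1}-c_i)\,c_i+c_{i-1,2}-c_{i,2}.$$
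Summing over a period yields $V\mathcal W=-\frac12\sum_i(c_{i+1}-c_i)^2$, so the second bracket vanishes as well.

Thus $\int\mathcal Lg\,d\nu=0$ for all $g\in C_c^\infty(\mathrm{Gr}_+)$. By Echeverría's theorem [EtK86, Theorem 4.9.17], the martingale problem has a stationary solution with marginal $\nu$. The coefficients are smooth and there is no explosion, so that solution is our diffusion. ∎

*Proof of Theorem 1.3.* By Proposition 2.2, $\nu$ is the image of (1.2), so Proposition 3.1 gives the stationary statement. The increments of $\mathbf G_t$ over unit time intervals are i.i.d. matrices with positive entries. By Birkhoff's theorem they contract Hilbert's projective metric by i.i.d. factors smaller than $1$. The projective distance between $\mathbf G_t(\cdot,I)$ and the stationary solution therefore tends to $0$ almost surely. ∎

*Proof of Corollary 1.4.* Start (3.1) from $\nu$ and let $\ell_t=\frac1n\sum_i\log|\tau_i(t)|$. Then
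$$\ell_t-\ell_0=\frac rn\int_0^t\mathcal W(v(u))\,du+\frac kn\sum_iB_i(t).$$
Since $\mathcal N(r/2)<\infty$, the function $\mathcal W$ is $\nu$-integrable. By the ergodic theorem, $(\ell_t-\ell_0)/t$ converges in $L^1$ to a variable with mean
$$\frac rn\int\mathcal W\,d\nu=-\frac rn\,\partial_r\log\mathcal N(r).$$
The difference $\ell_t-\log\|\Delta(t)\|$ depends only on the row space, so its law does not depend on $t$. Moreover $t^{-1}\log\|\Delta(t)\|\to f_k(n,r)$ in probability, because the entries of $\Delta(0)$ are nonzero and of one sign. The limit variable is thus the constant $f_k(n,r)$. Corollary 2.4 gives the other claims. ∎

## 4. Asymptotics of the free energy

From now on $k$ and $L$ are fixed, $n$ is large, and
$$\varepsilon=L/n,\qquad r=1/\varepsilon,\qquad\mathbf H_t=e^{-k(r^2+r/2)t}\,\mathbf G_{rt}.$$
The growth rate of $\mathbf H_t$ is $F_k^{(n)}=rf_k(n,r)-kr^2-kr/2$. We still write $B_i$ for the rescaled Brownian motions. The constants $c,C>0$ do not depend on $n$. For $1\leq a\leq k$, set $\varrho_a=\frac{k+1}2-a$, so that $|\varrho|^2=k(k^2-1)/12$.

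### 4.1. Limit of the exact formula

**Proposition 4.1.** *As $n\to\infty$, $F_k^{(n)}\to F_k^*$.*

*Proof.* Let $\psi=\Gamma'/\Gamma$ and choose $\mu$ with $\psi(\mu)=\log r$. From $\psi(y+\frac12)=\log y+\frac1{24y^2}+O(y^{-4})$ we get
$$\mu=r+\frac12-\frac1{24r}+O(r^{-3}).\tag{4.1}$$
Substitute $\lambda_a=\mu+\mathrm ix_a$ in (1.3). Then $f_k(n,r)=k\mu+\mathrm i\langle\sum_ax_a\rangle_n$, where $\langle\cdot\rangle_n$ is the normalized integral against the complex density
$$\prod_a\Big(\frac{\Gamma(\mu+\mathrm ix_a)}{\Gamma(\mu)\,r^{\mathrm ix_a}}\Big)^n\prod_{a<b}(x_a-x_b)\sinh\pi(x_a-x_b).$$
Since $n\psi'(\mu)\to L$ and $n\psi''(\mu)\to0$, the first product converges pointwise to $e^{-L|x|^2/2}$. Also
$$-\log\frac{|\Gamma(\mu+\mathrm ix)|^2}{\Gamma(\mu)^2}=\sum_{l\geq0}\log\Big(1+\frac{x^2}{(\mu+l)^2}\Big)\geq\sum_{l\geq0}\frac{x^2}{(\mu+l+|x|)^2}\geq\frac{x^2}{\mu+|x|}.$$
For $n\geq n_0$ with $n_0$ large, each factor of the first product is therefore bounded in modulus by $\exp\big(-x_a^2/(4/L+2|x_a|/n_0)\big)$. This dominates the growth of the second product. So dominated convergence applies to all moments and absolute moments, and the limit is the probability density with normalizing constant
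$$N(L)=\int_{\mathbb R^k}e^{-L|x|^2/2}\prod_{a<b}(x_a-x_b)\sinh\pi(x_a-x_b)\,dx.$$
We have $\prod_{a<b}2\sinh\pi(x_a-x_b)=\det(e^{2\pi\varrho_ax_b})$. The Vandermonde polynomial is harmonic, so its average under an isotropic Gaussian is its value at the mean. Completing the square in each term of the determinant gives
$$N(L)=C_k\,L^{-k^2/2}\,e^{2\pi^2|\varrho|^2/L}.\tag{4.2}$$

The denominator in (1.3) does not depend on $\mu$, and $s_k$ is translation invariant. Differentiating in $\mu$ gives $\langle\sum_a\psi(\mu+\mathrm ix_a)\rangle_n=k\log r$. Expand this to second order in $x$, using $|\psi'''(\mu+\mathrm ix)|\leq\psi'''(\mu)=O(r^{-3})$:
$$\mathrm i\,\psi'(\mu)\Big\langle\sum_ax_a\Big\rangle_n=\frac{\psi''(\mu)}2\,\langle|x|^2\rangle_n+O(r^{-3}).$$
As $\psi'(\mu)\sim r^{-1}$ and $\psi''(\mu)\sim-r^{-2}$, we obtain
$$\mathrm i\,r\Big\langle\sum_ax_a\Big\rangle_n\longrightarrow\partial_L\log N(L)=-\frac{k^2}{2L}-\frac{2\pi^2|\varrho|^2}{L^2}.$$
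Together with (4.1), this proves the claim. ∎

### 4.2. Uniform estimates

To exchange the limits $t\to\infty$ and $n\to\infty$, we show that the finite-time free energy is additive up to a bounded error.

Let $S$ be the signed shift on $\mathbb C^n$, given by $(Sf)_i=f_{i-1}$ with $f_0=\sigma f_n$. The matrix
$$\mathbf K_t=\mathbb E\,\mathbf H_t=\wedge^k\exp\big(t\varepsilon^{-2}(S-1)\big)$$
is the transition matrix of $k$ Poisson walkers of rate $\varepsilon^{-2}$, killed when two of them meet. It has an orthonormal eigenbasis
$$\varphi^{\mathbf p}(I)=n^{-k/2}\det\big(e^{2\pi\mathrm ip_ai/n}\big)_{a\leq k,\ i\in I},$$
indexed by $p_1>\dots>p_k$ in $(\mathbb Z+\frac{k-1}2)\cap(-\frac n2,\frac n2]$. Let
$$\varphi(I)=|\varphi^\varrho(I)|=n^{-k/2}\prod_{i<j\in I}2\sin\frac{\pi(j-i)}n.$$
This vector is positive and invariant under rotations. It is a left and right eigenvector of $\mathbf K_t$, with eigenvalue $e^{tE_n}$, where $E_n$ is real and bounded.

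**Proposition 4.2.** *There is $s>0$ such that for all large $n$, all $t\geq s$ and all $I,J\in\mathcal X$,*
$$\frac12\leq\frac{\mathbf K_t(J,I)}{e^{tE_n}\varphi(J)\varphi(I)}\leq2.\tag{4.3}$$

*Proof.* By Weyl's formulas, $\varphi^{\mathbf p}(I)/\varphi^\varrho(I)$ is a character of $U(k)$ evaluated at a unitary matrix. Its modulus is at most the dimension $\prod_{a<b}(p_a-p_b)/(b-a)$. The eigenvalue of $\varphi^{\mathbf p}$ has modulus
$$\exp\Big(-t\varepsilon^{-2}\sum_a\big(1-\cos(2\pi p_a/n)\big)\Big),$$
which is at most $e^{tE_n-ct|\mathbf p|^2}$ when $\mathbf p\neq\varrho$. In the spectral expansion of the ratio in (4.3), the terms $\mathbf p\neq\varrho$ therefore have a sum that tends to $0$ as $t\to\infty$, uniformly in $n,I,J$. ∎

Fix such an $s$, and let $T=2s$.

**Proposition 4.3.** *For all nonzero vectors $\eta,\omega$ with nonnegative entries,*
$$\mathbb E\bigg[\Big(\log\frac{\langle\eta,\mathbf H_T\,\omega\rangle}{\langle\eta,\varphi\rangle\langle\varphi,\omega\rangle}\Big)^2\bigg]\leq C.$$

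*Proof.* *Step 1: overlap of conditioned walkers.* Let $X$ be the Markov chain with transition probabilities $e^{-tE_n}\mathbf K_t(J,I)\varphi(J)/\varphi(I)$. Let $R$ be its transition matrix over time $\varepsilon^2$, and let $\Theta$ be the rotation by one site.

During a time $\varepsilon^2$, each of the events "no walker jumps" and "every walker jumps once" has probability bounded below, uniformly in the starting point. Hence
$$R=c\,\frac{1+\Theta}2+(1-c)R',$$
where $R'$ is stochastic and commutes with $\Theta$. After $N$ steps, a $\operatorname{Bin}(N,c)$ number $N'$ of steps have been of the first kind. Given $N'$, the state is some configuration rotated by an independent $\operatorname{Bin}(N',\frac12)$ amount. By unimodality, this amount lies in a given class modulo $n$ with probability at most $C(N'+1)^{-1/2}+1/n$. Taking $N=\lfloor t/\varepsilon^2\rfloor$, we obtain
$$\sup_{I,\,i}\ \mathbb P_I(i\in X_t)\leq C\varepsilon\,t^{-1/2},\qquad0<t\leq s.\tag{4.4}$$

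For two independent copies, let $\mathcal O_t=\varepsilon^{-1}\int_0^t|X_u\cap X'_u|\,du$. The Markov property and (4.4) give, with $t_0=0$,
$$\frac{\mathbb E\,\mathcal O_s^j}{j!}\leq C^j\int_{0<t_1<\dots<t_j<s}\prod_{l=1}^j\frac{dt_l}{\sqrt{t_l-t_{l-1}}}=\frac{(C\sqrt{\pi s})^j}{\Gamma(1+j/2)}.$$
Thus every exponential moment of $\mathcal O_s$ is bounded, uniformly in $n$ and in the starting points. The same holds for walkers that jump to the left.

*Step 2: bridges.* Fix $I,J$, and let $\mathrm E$ denote the expectation over two independent non-colliding bridges from $I$ to $J$ in time $T$. By (4.3), the first half of a bridge has density at most $4$ with respect to the chain of Step 1. The time-reversed second half has the same property with respect to the chain that jumps to the left. The Cauchy–Schwarz inequality gives $\mathrm E\,e^{2\mathcal O_T}\leq C$.

Let $M=\mathbf H_T(J,I)/\mathbf K_T(J,I)$, and let $\overline{\mathcal O}$ be the mean overlap of two independent samples from the quenched polymer measure. Gaussian integration gives
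$$\mathbb EM=1,\qquad\mathbb EM^2=\mathrm E\,e^{\mathcal O_T}\leq C,\qquad\mathbb E[M^2\overline{\mathcal O}]=\mathrm E\big[\mathcal O_Te^{\mathcal O_T}\big]\leq C.$$

*Step 3: lower tail.* We use an argument of Talagrand, as in [CH02, MF14]. By the Paley–Zygmund and Markov inequalities, there is a constant $C_1$ such that the event $\mathcal G=\{M\geq\frac12,\ \overline{\mathcal O}\leq C_1\}$ has probability at least $c$. For $B\in\mathcal G$ and $h$ in the Cameron–Martin space, the Jensen and Cauchy–Schwarz inequalities give
$$\log M(B+h)\geq\log M(B)-\|h\|\,\overline{\mathcal O}(B)^{1/2}\geq-\log2-\sqrt{C_1}\,\|h\|.$$
By Gaussian isoperimetry [Bor75], the probability of lying at Cameron–Martin distance greater than $y$ from $\mathcal G$ is at most $Ce^{-cy^2}$. Hence $\mathbb E(\log^-M)^2\leq C$.

By (4.3), the ratio in the statement is within a constant factor of a convex combination of such variables $M$. The conclusion follows because $(\log^-x)^2$ is convex and $(\log^+x)^2\leq x$. ∎

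**Corollary 4.4.** *Let $Y_j^{(n)}=\log\langle\varphi,\mathbf H_{jT}\varphi\rangle$. Then for all $j\geq0$,*
$$\big\|Y_j^{(n)}\big\|_{L^2}\leq Cj,\qquad\big|\mathbb EY_j^{(n)}-(j+1)TF_k^{(n)}\big|\leq C.$$

*Proof.* Split $[0,(i+j+1)T]$ into intervals of lengths $iT$, $T$ and $jT$. Condition on the noise in the two outer intervals and apply Proposition 4.3. It shows that $Y^{(n)}_{i+j+1}$ is within $C$, in $L^2$, of the sum of $Y_i^{(n)}$ and a copy of $Y_j^{(n)}$.

Since $Y_0^{(n)}=0$, the case $j=0$ gives the first bound. The sequence $a_j=\mathbb EY_{j-1}^{(n)}$ satisfies $|a_{i+j}-a_i-a_j|\leq C$ and $a_j/j\to TF_k^{(n)}$. Fekete's lemma gives the second bound. ∎

## 5. Proof of Theorem 1.6

### 5.1. Convergence of the propagators

Let $S_0$ be the ordinary cyclic shift on $\mathbb C^n$. For $\theta\in\mathbb C$, let $H_t^\theta$ solve the Itô equation
$$dH_t^\theta=\varepsilon^{-2}\big(e^{-\varepsilon\theta}S_0-1+\varepsilon\theta\big)H_t^\theta\,dt+\varepsilon^{-1/2}\operatorname{diag}(dB)\,H_t^\theta,\qquad H_0^\theta=1,$$
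and let $K_t^\theta=\mathbb EH_t^\theta$. Conjugation by the unitary matrix $\operatorname{diag}(e^{\varepsilon\theta_ki})_{1\leq i\leq n}$ turns $e^{-\varepsilon\theta_k}S_0$ into $S$. This has the following consequence, which also holds for $K$ and $\mathbf K$.

**(R)** For real $h$, this conjugation turns $H_t^{\theta_k+h}$ into $e^{t\theta_k/\varepsilon}$ times a real matrix. For $h=0$, the $k$-th exterior power of that real matrix is $\mathbf H_t$.

We couple the noises in a moving frame. Let $\mathcal C_i(t)=[i\varepsilon,(i+1)\varepsilon)-t/\varepsilon\subset\mathbb T$, and set
$$B_i(t)=\varepsilon^{-1/2}\int_0^t\!\int_{\mathcal C_i(u)}\xi(du,dx),\qquad U_tf=\varepsilon^{-1/2}\sum_if_i\,\mathbf 1_{\mathcal C_i(t)}.$$
The map $U_t:\mathbb C^n\to L^2(\mathbb T)$ is an isometry. The next statement is an intermediate disorder limit of the kind proved on the line in [AKQ14, Nic21].

**Proposition 5.1.** *For $t>0$, the map $\theta\mapsto A_t^\theta$ has an entire version. For every compact $\mathcal K\subset\mathbb C$,*
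$$\mathbb E\sup_{\theta\in\mathcal K}\|A_t^\theta\|_{\mathrm{HS}}^2<\infty,\qquad\mathbb E\sup_{\theta\in\mathcal K}\big\|U_tH_t^\theta U_0^*-A_t^\theta\big\|_{\mathrm{HS}}^2\longrightarrow0.$$
*For $u<t$, the kernel of $U_tK_{t-u}^\theta U_u^*$ converges to that of $P_{t-u}^\theta$, uniformly on $\mathbb T^2\times\mathcal K$.*

*Proof.* For $x\in\mathcal C_i(t)$ and $y\in\mathcal C_j(u)$, the kernel in the last statement equals
$$\frac1L\sum_\kappa e^{\mathrm i\kappa\varepsilon(i-j)}\exp\Big((t-u)\,\varepsilon^{-2}\big(e^{-\varepsilon(\theta+\mathrm i\kappa)}-1+\varepsilon\theta\big)\Big),$$
where $\kappa$ runs over $\frac{2\pi}L\mathbb Z\cap(-\frac\pi\varepsilon,\frac\pi\varepsilon]$. We have $\varepsilon(i-j)=x-y+(t-u)/\varepsilon+O(\varepsilon)$ modulo $L$. Each summand therefore tends to $e^{\mathrm i\kappa(x-y)+(t-u)(\theta+\mathrm i\kappa)^2/2}$, and its modulus is at most $e^{(t-u)(C-c\kappa^2)}$. This proves the last statement. By Parseval's identity it also shows that, on bounded time intervals, both kernels satisfy
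$$\sup_y\int_{\mathbb T}|\text{kernel}(x,y)|^2\,dx\leq C(t-u)^{-1/2}.\tag{5.1}$$

The chaos expansion of $U_tH_t^\theta U_0^*$ is (1.4) with each $P^\theta_{t'-u}$ replaced by $U_{t'}K^\theta_{t'-u}U_u^*$. By the Itô isometry and (5.1), the $j$-th term of either expansion has mean square Hilbert–Schmidt norm at most $C^{j+1}/\Gamma(\frac{j+1}2)$. Replacing the $j+1$ kernels one at a time and using dominated convergence, we see that each term converges.

So $U_tH_t^\theta U_0^*\to A_t^\theta$ in mean square for each $\theta$, with bounds that are locally uniform in $\theta$. The left side is entire in $\theta$. For analytic functions, the supremum over $\mathcal K$ is controlled by the $L^2$ norm over a neighbourhood of $\mathcal K$, and the remaining claims follow. ∎

### 5.2. Zeros of minors

Real-rootedness of the following kind is classical for periodic totally nonnegative matrices (see for instance [LP12]). We derive the form that we need from a theorem of Gantmacher and Krein (see [Karp17]). It states that if a real $N\times(N+d)$ matrix has rank $N$ and nonnegative maximal minors, then for each real vector $g$ in its kernel, the sequence $(-1)^jg_j$ has at most $d-1$ sign changes after its zeros are removed.

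**Proposition 5.2.** *Let $M(\zeta)$ be a finite product of positive diagonal matrices and of matrices $1+\delta\zeta S_0$ with $\delta>0$. If a $k\times k$ minor of $M(\zeta)$ is not identically zero, then its nonzero roots satisfy $(-1)^k\zeta^n\in(0,\infty)$.*

*Proof.* Replace $\zeta S_0$ by the shift on $\mathbb Z$ and extend the diagonal matrices periodically. The product becomes a banded, $n$-periodic matrix $\widetilde M$, all of whose minors are nonnegative by the Cauchy–Binet formula. For periodic $f$, it maps the sequence $\zeta^{-i}f_i$ to $\zeta^{-i}(M(\zeta)f)_i$.

Let the minor have rows $I$ and columns $J$. Let $M'$ be the submatrix of $\widetilde M$ with rows $I+n\mathbb Z$ and columns $J+n\mathbb Z$. Its rows are linearly independent. Indeed, a nontrivial finite relation with coefficients $u_i$ would give the left null vector $\big(\sum_lu_{i+ln}\zeta^{-i-ln}\big)_{i\in I}$ of the $k\times k$ submatrix. This vector is nonzero for all but finitely many $\zeta$, so the minor would vanish identically.

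Suppose that the minor vanishes at $\zeta\neq0$, and renumber the columns of $M'$ increasingly by $\mathbb Z$. We obtain a sequence $g$ with
$$M'g=0,\qquad g_{j+k}=\zeta^{-n}g_j,\qquad g_{j_0}=1\ \text{ for some }j_0.$$
Any $N$ consecutive rows of $M'$ are supported in $N+d$ consecutive columns, with $d$ independent of $N$. Apply the Gantmacher–Krein theorem to $\Re g$ on windows that exhaust $\mathbb Z$, and restrict to the indices $j_0+lk$. It follows that the sequence $\Re\big[((-1)^k\zeta^{-n})^l\big]$, $l\in\mathbb Z$, has finitely many sign changes. This forces $(-1)^k\zeta^{-n}>0$. ∎

### 5.3. Growth of matrix elements

**Proposition 5.3.** *Let $\mathbf A_j$ be the product of the first $j$ terms of an i.i.d. sequence of compact operators on a separable Hilbert space, with $\mathbb E\log^+\|\mathbf A_1\|<\infty$. Suppose that $\chi=\lim j^{-1}\log\|\mathbf A_j\|>-\infty$. Let $(\eta_a)$ and $(\omega_b)$ be sequences with dense linear span. Then for every $\delta>0$ there is $N$ such that*
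$$\liminf_{j\to\infty}\ \mathbb P\Big(\max_{a,b\leq N}|\langle\eta_a,\mathbf A_j\omega_b\rangle|\geq e^{j(\chi-\delta)}\Big)\geq1-\delta.$$

*Proof.* We may regard the space as real, after adding $\mathrm i\eta_a$ and $\mathrm i\omega_b$ to the two sequences. Extend the i.i.d. sequence to negative times. The semi-invertible Oseledets theorem [GTQ14] provides a stationary sequence of measurable splittings $\mathcal E_j\oplus\mathcal V_j$ with the following properties:

- $\mathcal E_j$ is nonzero and finite-dimensional, and $\mathbf A_j\mathcal E_0=\mathcal E_j$;
- nonzero vectors of $\mathcal E_0$ grow at rate $\chi$;
- $\mathcal V_0$ is closed, and its vectors grow at a rate smaller than $\chi$.

Take $N$ large. With probability at least $1-\delta/2$, some $\omega_b$ with $b\leq N$ lies outside $\mathcal V_0$. In that case $\mathbf A_j\omega_b=g_j+o(\|g_j\|)$, where $g_j\in\mathcal E_j$ and $j^{-1}\log\|g_j\|\to\chi$.

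Since $\mathcal E_j$ is finite-dimensional and its law does not depend on $j$, we can also arrange that for each $j$, with probability at least $1-\delta/2$, every $g\in\mathcal E_j$ satisfies $\max_{a\leq N}|\langle\eta_a,g\rangle|\geq\|g\|/N$. Intersecting the two events gives the claim. ∎

### 5.4. Conclusion

Let $\Sigma=\{\theta:|\Im(\theta-\theta_k)|<\pi/L\}$. We will show that
$$F_k(\theta)=F_k^*+\frac k2\,\Re\big[(\theta-\theta_k)^2\big],\qquad\theta\in\overline\Sigma.\tag{5.2}$$
For $\theta\in\overline\Sigma$, the $k$ largest exponents without noise are $\frac12\Re\big[(\theta-\theta_k+2\pi\mathrm i\varrho_a/L)^2\big]$. So (5.2) says that
$$F_k(\theta)=\gamma_1^0(\theta)+\dots+\gamma_k^0(\theta)-\frac{k^2}{2L}-\frac k{24}.$$
Both sides have period $2\pi\mathrm i/L$, since this shift of $\theta$ conjugates $A_t^\theta$ by $e^{2\pi\mathrm ix/L}$. The formula then holds on all of $\mathbb C$, and taking differences in $k$ gives Theorem 1.6.

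For $k$-tuples $x,y$ of distinct points of $\mathbb T$, define the entire function
$$D_j^{x,y}(\theta)=\det\big[(P_s^\theta A_{jT}^\theta P_s^\theta)(x_a,y_b)\big]_{a,b=1}^k.$$
It is the matrix element of $\wedge^kA_{jT}^\theta$ between the vectors $\bigwedge_a\overline{P_s^\theta(x_a,\cdot)}$ and $\bigwedge_bP_s^\theta(\cdot,y_b)$. The operator $\wedge^kP_s^\theta$ and its adjoint are injective and map into continuous functions. Hence both families of vectors have dense span as $x,y$ run over a countable dense set, and Proposition 5.3 applies to them.

By Proposition 5.1, $D_j^{x,y}$ is the limit in probability, locally uniformly in $\theta$, of $\pm\varepsilon^{-k}$ times a minor of $K_s^\theta H_{jT}^\theta K_s^\theta$.

*Step 1: the point $\theta_k$.* Let $\phi_a(x)=L^{-1/2}e^{-2\pi\mathrm i(a-1)x/L}$ for $1\leq a\leq k$, and set
$$Y_j=\log\big|\det\big(\langle\phi_a,A_{jT}^{\theta_k}\phi_b\rangle\big)_{a,b}\big|.$$
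By (R), $Y_j^{(n)}$ is the same expression for $H_{jT}^{\theta_k}$ and the corresponding Fourier vectors of $\mathbb C^n$. The images of these vectors under $U_t$ converge to the $\phi_a$ up to phases. So $e^{Y_j^{(n)}}\to e^{Y_j}$ in probability. By Corollary 4.4, $Y_j$ is finite and $Y_j^{(n)}\to Y_j$ in $L^1$. Together with Proposition 4.1, this yields
$$\|Y_j\|_{L^2}\leq Cj,\qquad|\mathbb EY_j-(j+1)TF_k^*|\leq C.\tag{5.3}$$

Let $\pi(x)=\prod_{a<b}|\sin(\pi(x_a-x_b)/L)|$. Apply (4.3) to both outer factors of the positive matrix $\mathbf K_s\mathbf H_{jT}\mathbf K_s$ and let $n\to\infty$. We obtain, almost surely,
$$c\,\pi(x)\pi(y)\,e^{Y_j}\leq|D_j^{x,y}(\theta_k)|\leq C\,\pi(x)\pi(y)\,e^{Y_j}.\tag{5.4}$$
Since $Y_j\leq\log\|{\wedge^k}A_{jT}^{\theta_k}\|$, (5.3) shows that $F_k(\theta_k)>-\infty$. The same inequality, Proposition 5.3 and (5.4) imply that $Y_j/(jT)\to F_k(\theta_k)$ in probability. By (5.3) this sequence is uniformly integrable and its mean tends to $F_k^*$. Hence $F_k(\theta_k)=F_k^*$, which is Corollary 1.7.

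*Step 2: real shifts.* Let $h\in\mathbb R$ and let $\mathcal T_a=e^{a\partial_x}$. Then $P_t^{\theta+h}=e^{t(\theta h+h^2/2)}\mathcal T_{th}P_t^\theta$. White noise is invariant under shears, so (1.4) gives
$$A_t^{\theta+h}\overset{(d)}=e^{t(\theta h+h^2/2)}\,\mathcal T_{th}A_t^\theta.\tag{5.5}$$
Thus $|D_j^{x,y}(\theta_k+h)|$ has the law of $e^{k(jT+2s)h^2/2}|D_j^{x',y'}(\theta_k)|$, where $x',y'$ are deterministic translates of $x,y$. The bounds in (5.4) are translation invariant. Therefore
$$\frac1{jT}\log|D_j^{x,y}(\theta_k+h)|\longrightarrow F_k^*+\frac{kh^2}2\qquad\text{in probability.}\tag{5.6}$$

*Step 3: the open strip.* Set $\zeta=e^{-\varepsilon\theta}$. Up to a nonvanishing scalar, $e^{-\operatorname{diag}B(t)/\sqrt\varepsilon}H_t^\theta$ solves an ordinary linear differential equation with continuous coefficients. By the Euler scheme, $K_s^\theta H_{jT}^\theta K_s^\theta$ is a nonvanishing scalar times a locally uniform limit of products as in Proposition 5.2.

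The condition $(-1)^ke^{-\theta L}>0$ holds nowhere in $\Sigma$. Apply Hurwitz's theorem, first to the Euler scheme and then along a subsequence of $n$. Almost surely, $D_j^{x,y}$ either vanishes identically or has no zero in $\Sigma$, and (5.4) excludes the first case. By (R), the ratio $D_j^{x,y}(\theta_k+h)/D_j^{x,y}(\theta_k)$ is real for real $h$, hence positive. We may therefore define
$$g_j(z)=\frac1{jT}\log\frac{D_j^{x,y}(\theta_k+z)}{D_j^{x,y}(\theta_k)}$$
as an analytic function on $|\Im z|<\pi/L$ that is real on $\mathbb R$ and vanishes at $0$.

On a compact set of $\theta$, we have $|D_j^{x,y}(\theta)|\leq C\|A_{jT}^\theta\|^k$. Submultiplicativity, Proposition 5.1 and the law of large numbers show that this is almost surely at most $e^{Cj}$ for large $j$.

By (5.6), any subsequence of $j$ has a further subsequence along which (5.6) holds almost surely for all rational $h$. Along it, the functions $\Re g_j$ are locally uniformly bounded above. Since $g_j(0)=0$, the Borel–Carathéodory inequality shows that the $g_j$ are locally bounded. By Vitali's theorem, $g_j(z)\to kz^2/2$ throughout the strip. Hence for every $\theta\in\Sigma$ and all $x,y$,
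$$\frac1{jT}\log|D_j^{x,y}(\theta)|\longrightarrow F_k^*+\frac k2\,\Re\big[(\theta-\theta_k)^2\big]\qquad\text{in probability.}$$
This limit is at most $F_k(\theta)$, so $F_k(\theta)$ is finite. Proposition 5.3 gives the reverse inequality. This proves (5.2) on $\Sigma$.

*Step 4: the boundary of the strip.* By Proposition 5.1, the functions $\theta\mapsto2^{-j}\,\mathbb E\log\|{\wedge^k}A_{2^j}^\theta\|$ are subharmonic on $\mathbb C$. They decrease to $F_k$, which is not identically $-\infty$. So
$$F_k(\theta)-\frac k2\,\Re\big[(\theta-\theta_k)^2\big]$$
is subharmonic. By (5.5) it depends only on $\Im\theta$. It is therefore a convex function of $\Im\theta$, and in particular it is continuous. Formula (5.2) extends to $\overline\Sigma$, and Theorem 1.6 is proved. ∎
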